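# Deterministic Fully Dynamic All-Pairs Shortest Paths with a Single-Exponential Approximation Factor

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic algorithm for fully dynamic All-Pairs Shortest Paths (APSP) in undirected $n$-vertex graphs. For polynomially bounded edge lengths and a precision parameter $\epsilon$, it has approximation factor $2^{O(1/\epsilon)}$ and worst-case update time $O(n^\epsilon)$. A distance query takes time $2^{O(1/\epsilon)}$, and a path $P$ can be reported in time $2^{O(1/\epsilon)}\cdot|E(P)|$. The best published deterministic approximation factor for this update time is $2^{\mathrm{poly}(1/\epsilon)}$. The best published factor is $(1/\epsilon)^{O(1/\epsilon)}$ even if randomization, an oblivious adversary and amortization are all allowed. Our algorithm applies for $\epsilon$ as small as $\Theta(\sqrt{\log\log n/\log n})$.

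The main tool is a new deterministic construction of clusters that withstand edge deletions. It uses no expanders, flows or cut-matching games. The diameter of its clusters grows by a constant factor only when their number drops by a factor $n^{\Theta(\epsilon)}$. We show how to pay for these diameters once, rather than once per level of a hierarchy.

## 1 Introduction

In fully dynamic APSP, an undirected $n$-vertex graph $G$ with edge lengths in $[1,\Lambda]$ undergoes edge insertions and deletions. An algorithm with *approximation factor* $\alpha$ supports two queries:

- dist-query$(u,v)$ returns a number between $\mathrm{dist}_G(u,v)$ and $\alpha\cdot\mathrm{dist}_G(u,v)$.
- shortest-path-query$(u,v)$ returns a $u$-$v$ path, not necessarily simple, of length at most $\alpha\cdot\mathrm{dist}_G(u,v)$.

The basic question is how small $\alpha$ can be when an update may take time $n^\epsilon$. Deterministic algorithms are the most useful, because they remain correct when updates depend on earlier answers. This is what happens when APSP is a subroutine of another algorithm.

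**Randomized algorithms.** For decremental graphs and an oblivious adversary, Chechik [Che18] obtained approximation $O(1/\epsilon)$. For fully dynamic graphs and an oblivious adversary, Forster, Goranci, Nazari and Skarlatos [FGNS23] obtained $(256/\epsilon^2)^{4/\epsilon}$, with amortized update time $\tilde O(n^\epsilon)$ and query time $\tilde O(n^{\epsilon/8})$.

**Deterministic algorithms.** Chen et al. [CGHPS20] obtained approximation $(1/\epsilon)^{O(1/\epsilon)}$ when there are only insertions. Deletions were handled in [Chu21, BGS21]. Chuzhoy and Zhang [CZ23], whose work is our starting point, handled both kinds of updates, with approximation $(\log\log n)^{2^{O(1/\epsilon^3)}}$ and amortized update time $O(n^\epsilon\log\Lambda)$.

Two later algorithms have worst-case bounds. Kyng, Meierhans and Probst Gutenberg [KMP24] achieve approximation $\exp(O(\log^{6/7}n\log\log n))$ with update time $\exp(O(\log^{20/21}n\log\log n))$. The work closest to ours is by Haeupler, Long and Saranurak [HLS24]. It achieves approximation $2^{\mathrm{poly}(1/\epsilon)}$, update time $O(n^\epsilon)$ and query time $O(\log\log n/\epsilon^4)$.

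**Lower bounds.** Under the 3-SUM conjecture, update and query time $n^\epsilon$ require approximation $\Omega(1/\epsilon)$ [ABKZ22, ABF23, JX23]. We prove no lower bounds here.

### 1.1 Our Results

**Theorem 1.1.** *There is an absolute constant $c$ and a deterministic algorithm for fully dynamic APSP with the following guarantees. Let $c\sqrt{\log\log n/\log n}\le\epsilon\le1$ and $L=1+\log_n\Lambda$, and let $G$ start with no edges. The approximation factor is $2^{O(1/\epsilon)}$, and the worst-case update time is $O(n^\epsilon L)$. A dist-query takes time $2^{O(1/\epsilon)}L$. A shortest-path-query that returns $P$ takes time $2^{O(1/\epsilon)}(L+|E(P)|)$.*

A non-empty initial graph can be inserted edge by edge. For $\Lambda\le\mathrm{poly}(n)$ and constant $\epsilon$, the query times are $O(1)$ and $O(|E(P)|)$. For small non-constant $\epsilon$, the queries of [HLS24] are faster than ours. That algorithm can also report simple paths, which ours does not. Two choices of $\epsilon$ give the following.

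**Corollary 1.2.** *For $\Lambda\le\mathrm{poly}(n)$, fully dynamic APSP has deterministic algorithms with:*

- *approximation $\log n$ and worst-case update time $n^{O(1/\log\log n)}$;*
- *approximation $2^{O(\sqrt{\log n/\log\log n})}$ and worst-case update time $2^{O(\sqrt{\log n\log\log n})}$.*

### 1.2 Our Techniques

As in earlier work, we use $k=\Theta(1/\epsilon)$ levels, each smaller than the previous one by a factor $q=n^{\Theta(\epsilon)}$. A level first replaces vertices by nearby *landmarks*. This is the construction of Andoni, Stein and Zhong [ASZ20], also used in [KMP24], with the bounded clusters of Thorup and Zwick [TZ01]. It loses a constant factor in distances, but leaves too many connections between the landmarks. Discarding most of them in a way that survives deletions is the difficult step, and we can afford only a constant loss per level.

**Robust clusters.** The usual tools here are well-connected graphs and routers [Chu23, HHT24, CP25], whose fast constructions have diameter $2^{\mathrm{poly}(k)}$. We instead group the connections into clusters of diameter $2^{O(g)}$, where the number of clusters is smaller by a factor $q^g$ than the number of vertices we started from.

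The construction pairs up edges and recurses on many small instances. Similar recursions appear in short cycle decomposition [LSY19, PY19] and in [BKW03, Wag02]. We add two steps. When pairing gets stuck, it exposes a clique, which becomes a cluster. After each recursive call, a second call merges clusters from different instances, and this pays for the doubling of lengths. Our pruning rule for cliques is in the spirit of self-pruning [HR25].

**Ranks.** A cluster enters the next level as a *supernode*, as in [Chu21, CZ23]. The *weights* of its edges ignore its diameter, which is recorded in its *rank*. Later levels merge supernodes starting from their small number, so ranks add up to only $O(k)$ over the whole hierarchy. Weights grow by a constant factor per level, and true lengths exceed weights by a factor exponential in the rank.

**Limiting the spread of updates.** If one deletion caused $q$ deletions at the next level, the hierarchy would be useless. We attach supernodes through *ports* that have private, edge-disjoint support, so a deletion destroys at most two ports on average. We compress long paths with shortcuts of polylogarithmic congestion; see [ABDGW24] for related hopsets. Insertions and queries follow chains of landmarks, much like the covering chains of [CZ23].

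**Organization.** Section 2 fixes the parameters. Section 3 states our main technical result, on sparsifying walks. Section 4 derives from it an APSP algorithm for batched updates. Section 5 proves the technical result using a clustering theorem, which Section 6 proves. The Appendix completes the proof of Theorem 1.1 and constructs the shortcuts.

## 2 Preliminaries

We work on a word RAM with $\Theta(\log n)$-bit words, and logarithms are to base 2. Auxiliary graphs may have parallel edges, and their vertices are the endpoints of their edges. A walk may consist of a single vertex. Edges are *alive* until they *die*, and a dead edge never returns. A walk is alive if all its edges are.

Let $C\ge10^4$ be a sufficiently large absolute constant, and let $k=\lceil C/\epsilon\rceil$. Let $q$ be the least power of 2 with $q^k\ge n^2$. No exponent written as $O(1)$ below depends on $C$, so each bound $q^{O(1)}$ is $O(n^\epsilon)$. If $c$ is large enough in terms of $C$, then $k^2\le\log n$ and
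$$(\log n)^{Ck}\le q. \tag{1}$$
We use (1) freely to bound factors $(\log n)^{O(k)}$ by $q$. Note that $q^{O(k)}=n^{O(1)}$.

We also set $\gamma=\log n$, $\lambda=21$ and $\beta=\lambda^2$. Note that $\gamma\ge10^4k$.

## 3 Ranked Graphs and Walk Sparsification

A *ranked graph* has positive integer edge weights $w(e)\le n^{O(1)}$ and integer vertex ranks $r(v)\ge0$. For an integer $b\ge0$ and an edge $e=(x,y)$, we write $r_b(e)=\max\{b,r(x),r(y)\}$.

**Definition 3.1.** A *valid input* consists of a ranked graph $X$, a *base rank* $b$, a number $1\le\nu\le q^{2k}$, and a multiset $\mathcal W$ of walks in $X$, such that:

- **(W1)** Each walk has at most $q$ edges, and its inner vertices have rank at most $b$.
- **(W2)** The walks have at most $\nu$ distinct endpoints. For each $l>b$, at most $\nu q^{b-l}$ of these have rank $l$.
- **(W3)** $|\mathcal W|\le\nu q^{O(1)}$, and each edge occurs at most $q^{O(1)}$ times in the walks.

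**Theorem 3.2.** *Given a valid input, a deterministic algorithm computes in time $\nu q^{O(1)}$ a ranked graph $S$ with at most $\nu q^{50}$ edges. Each edge of $S$ is an edge of $X$ or a* port. *A port joins a vertex of $X$ to a new vertex, called a* supernode, *and has weight at most $2\max_{W\in\mathcal W}w(W)$. The following hold.*

- **(S1)** *For each $W\in\mathcal W$, the algorithm computes a walk $W^*$ in $S$, its* substitute, *with the same endpoints and $w(W^*)\le8w(W)$. Each edge of $S$ lies on at most $q^{O(1)}$ substitutes.*
- **(S2)** *For each $l$, there are at most $\nu q^{6+b-l}$ new supernodes of rank $l$.*
- **(S3)** *The edges of $X$ may die online, in at most $k$ batches. After a batch of $f$ deaths, the algorithm spends time $fq^{O(1)}$ and declares at most $2f$ ports dead.*
- **(S4)** *Given two alive ports $e=(x,K)$ and $e'=(x',K)$ of a supernode $K$, possibly equal, the algorithm finds an alive $x$-$x'$ walk $P$ in $X$. It has at least two edges, is found in time $2^{O(k)}|E(P)|$, and satisfies*
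$$\sum_{e''\in P}\beta^{r_b(e'')}w(e'')\le\beta^{r(K)}\big(w(e)+w(e')\big).$$

## 4 From Walk Sparsification to APSP

In this section we prove the following theorem. Appendix A derives Theorem 1.1 from it.

**Theorem 4.1.** *Let $G$ have integer lengths in $[1,n^2]$. Suppose $G$ undergoes batches $1,\dots,k$ of updates, where batch $i$ has at most $2q^{k-i+1}$ updates. A deterministic algorithm initializes in time $q^{k+O(1)}$ and processes batch $i$ in time $q^{k-i+O(1)}$. After batch $k$, it answers both kinds of queries with approximation $2^{O(k)}$, in time $2^{O(k)}$ and $2^{O(k)}(1+|E(P)|)$, respectively.*

Fix a large absolute constant $c_0\le k$, and let
$$N_j=q^{k-j+c_0},\qquad\nu_j=N_j/q^{52},\qquad Q=q^{53}.$$

We build ranked graphs $H_0,\dots,H_k$. The graph $H_0$ is the initial graph $G$, and $H_i$ is built during batch $i$. Vertices of $G$ have rank 0, and the weight of an edge of $G$ is its length.

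Each level $j<k$ creates new edges, called shortcuts and ports, and new supernodes. An edge may belong to several of the graphs, and it dies in all of them at once. Once built, $H_j$ does not change, and distances in it are measured ignoring later deaths. We maintain two invariants:

- **(I1)** $|E(H_j)|\le N_j$.
- **(I2)** For each $l$, the levels below $j$ create at most $\nu_jq^{8j-l}$ supernodes of rank $l$.

### 4.1 Level-$j$ Data Structure

Fix $j<k$, and let $d$ denote distance in $H_j$. We add the subscript $j$ to our notation only when needed.

**Landmarks.** Given a set $A$ of *landmarks*, let $\rho(x)=d(x,A)$, and define the *ball* $B(x)=\{y:d(x,y)<\rho(x)\}$. If $\rho(x)<\infty$, fix a nearest landmark $p(x)$ and a shortest path $\pi(x)$ from $x$ to $p(x)$. A ball contains no landmarks. The ball of a landmark is empty.

We choose $A$ in three steps.

1. Include all vertices of rank above $8j$ or degree above $Q$.
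2. Run Dijkstra's algorithm from each other vertex, until it reaches a landmark, exhausts the component, or settles $Q$ vertices. Add a greedy hitting set for the resulting sets of $Q$ vertices. Now every ball has at most $Q$ vertices.
3. Add every vertex that lies in more than $Q^2$ balls. This only shrinks the balls.

By (I1) and (I2), each step adds $O(\nu_j\log n/q)$ vertices, so $|A|\le\nu_j$. In the end, every vertex lies in at most $Q^2$ balls.

**Regions.** A non-landmark $x$ is the *root* of one region $R_x$, which consists of all edges with an endpoint in $B(x)$. Note that $\pi(x)\subseteq R_x$. A landmark $x$ is the root of one region $\{e\}$ for each incident edge $e$.

A region has at most $Q^2$ edges, and an edge lies in $O(Q^2)$ regions. Hence a non-landmark is a vertex of $q^{O(1)}$ regions. For $y\in V(R)$, let $d_R(y)$ be the distance in $R$ from the root to $y$. We store all these distances and the corresponding shortest paths.

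**Shortcuts.** A *shortcut* is a new edge that stands for a path of $H_j$ and has the same weight. It dies when an edge of that path dies. The following lemma is proved in Appendix B.

**Lemma 4.2.** *In time $N_jq^{O(1)}$ we can add shortcuts to $H_j$, obtaining a graph $H_j^+$, as follows. The path of each shortcut avoids landmarks and has at most $Q$ edges. Each edge lies on $O(\log^2n)$ such paths. For all $x$ with $\rho(x)<\infty$ and all $y\in B(x)$, we also obtain an $x$-$y$ walk in $H_j^+$ with at most $q/4$ edges and weight at most $9\rho(x)$. The vertices of this walk lie in $\bigcup_{y'\in B(x)}B(y')$.*

**The sparsifier.** Let $R$ be a region whose root $x$ has $\rho(x)<\infty$, and let $y\in V(R)$. Take a shortest $x$-$y$ path in $R$. If $x$ is not a landmark, replace its prefix up to its last vertex in $B(x)$ by the walk from Lemma 4.2. The resulting walk has weight at most $9\rho(x)+d_R(y)$ and at most $q/4+1$ edges. Its inner vertices are non-landmarks.

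Compress $\pi(x)$ and $\pi(y)$ in the same way. Concatenating the three walks gives a walk $W(R,y)$ from $p(x)$ to $p(y)$. Since $\rho(y)\le\rho(x)+d_R(y)$,
$$w(W(R,y))\le19\rho(x)+d_R(y)+10\rho(y)\le29\big(\rho(x)+d_R(y)\big). \tag{2}$$

These walks form a valid input with $X=H_j^+$, $b=8j$ and $\nu=\nu_j$. Property (W1) holds because all inner vertices are non-landmarks. Property (W2) follows from $|A|\le\nu_j$ and (I2).

For (W3), consider an edge of $W(R,y)$. It lies in $R$, or in $R_y$, or has an endpoint in $B(y')$ for some $y'\in B(x)\cup B(y)$. For a fixed edge, only $q^{O(1)}$ pairs $(R,y)$ satisfy one of these conditions.

Let $S_j$ be the graph given by Theorem 3.2. By (S2), a level $j'<j$ creates at most
$$\nu_{j'}q^{6+8j'-l}=\nu_jq^{8j-l}\cdot q^{6-7(j-j')}$$
supernodes of rank $l$. Summing over $j'$ shows that (I2) is maintained. In particular, all ranks are at most $8k+c_0\le9k$. The largest weight grows by a factor $q^{O(1)}$ per level, so it remains $n^{O(1)}$.

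**Damage.** A region $R$ becomes *damaged* when an edge dies in $R$, in $\pi(y)$, or in the substitute $W(R,y)^*$, for some $y\in V(R)$. By the bounds above and (S1), one death damages at most $q^{O(1)}$ regions of the level. We find them using reverse pointers. We likewise record which paths $\pi(y)$ are alive.

**The last level.** Level $k$ has no landmarks, so its balls are the components of $H_k$. We compute all shortest paths in $H_k$, in time $q^{O(1)}$. Its regions are never damaged.

### 4.2 Processing a Batch

For $i\le k+1$, consider pairs $(x,j)$, where $x$ is a vertex and $0\le j\le i$. The *$i$-closure* of a set of pairs is its smallest superset with the following property. Whenever it contains $(x,j)$ with $j<i$, it contains $(x,j+1)$, and also $(p_j(x),j+1)$ if $p_j(x)$ is defined. The closure of one pair has at most $2^{k+2}$ pairs.

We view batch $i$ as deletions of existing edges followed by insertions of new edges. It is processed as follows.

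1. The deleted edges die. Then, for $j=0,\dots,i-1$ in order, we kill the affected level-$j$ shortcuts. We report the newly dead edges of $H_j^+$ to the algorithm of Theorem 3.2, which kills some level-$j$ ports.
2. Each inserted edge becomes a *seed* of type 0. For each level-$j$ region that has just become damaged, its alive edges become seeds of type $j$.
3. We let $I_i$ be the $i$-closure of all pairs $(x,j)$ such that $x$ is an endpoint of a seed of type $j$.
4. The graph $H_i$ consists of the alive edges of $S_{i-1}$, the seeds, and the following edges. For each $(x,j)\in I_i$ with $j<i$, and each $y$ with $x\in B_j(y)$, we include the alive edges of the level-$j$ region $R_y$.
5. We build the level-$i$ data structure on $H_i$.

Suppose the batch has $f$ updates. By Lemma 4.2 and (S3), each level in Step 1 multiplies the number of newly dead edges by $O(\log^2n)$. By (1), at most $qf$ edges die in total.

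Hence there are at most $fq^{O(1)}$ seeds. The graph $H_i$ has at most $fq^{c_1}$ edges outside $S_{i-1}$, for a constant $c_1$ that does not depend on $c_0$. Also $|E(S_{i-1})|\le\nu_{i-1}q^{50}=N_i/q$. Since $f\le2q^{k-i+1}$, Invariant (I1) holds if $c_0$ is large enough. The total time is $N_iq^{O(1)}$, as required.

### 4.3 Responding to Queries

Given $u$ and $v$, let $I_{k+1}$ be the $(k+1)$-closure of $\{(u,0),(v,0)\}$. We build a *query graph* $H_{k+1}$ with two kinds of edges, for each $j\le k$:

- For each $(x,j)\in I_{k+1}$ such that $\pi_j(x)$ is defined and alive, an edge $(x,p_j(x))$ of weight $\rho_j(x)$.
- For all $(x,j),(y,j)\in I_{k+1}$ such that $y\in B_j(x)$ and the level-$j$ region $R_x$ is undamaged, an edge $(x,y)$ of weight $d_j(x,y)$.

This graph has size $2^{O(k)}$. We compute the $u$-$v$ distance $D$ in it and return $\beta^{9k}D$. The next two claims complete the proof of Theorem 4.1.

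**Claim 4.3.** *If $D<\infty$, we can find a $u$-$v$ path $P$ in the current graph $G$ of length at most $\beta^{9k}D$, in time $2^{O(k)}(1+|E(P)|)$.*

**Proof.** We assign *costs* to edges. An edge of $G$ costs its length. A shortcut costs the total cost of its path. A port $e$ of a supernode $K$ costs $\beta^{r(K)}w(e)$.

By induction on $j$, every edge $e$ of $H_j^+$ (or of $H_k$, for $j=k$) costs at most $\beta^{r_{8j}(e)}w(e)$. For a new shortcut this holds because every vertex on its path has rank at most $8j$. For all other edges it is immediate.

Each edge of $H_{k+1}$ stands for an alive path of the same weight in some $H_j$. We thus get an alive $u$-$v$ walk of cost at most $\beta^{9k}D$.

For $j=k-1,\dots,0$, we now remove the edges created at level $j$. At this point the walk uses no edge created at a later level. So every visit to a level-$j$ supernode enters and leaves through two of its ports. We replace these two edges by the walk from (S4), and then replace every level-$j$ shortcut by its path.

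Neither operation increases the cost or decreases the number of edges, and the walk stays alive. In the end it lies in $G$. $\square$

**Claim 4.4.** $D\le1000^{k+1}\cdot\mathrm{dist}_G(u,v)$.

**Proof.** A *$j$-tour* is a $u$-$v$ walk cut into segments, which may be single vertices. Each segment has a label in $\{j,\dots,k+1\}$, and the following must hold:

- A segment labeled $a$ consists of alive edges of $H_a$.
- The first and last segments are labeled $k+1$.
- If consecutive segments with labels $a<a'$, in either order, meet at $x$, then $(x,a)\in I_{a'}$.

Take a shortest $u$-$v$ path in $G$. Label each edge by the batch that inserted it, or by 0 if it is an initial edge. Add single-vertex segments labeled $k+1$ at both ends. This is a 0-tour. A $(k+1)$-tour is a walk in $H_{k+1}$. So it suffices to turn a $j$-tour into a $(j+1)$-tour of at most 1000 times its weight.

Merge consecutive segments labeled $j$, and cut each such segment into *steps*. A step from a landmark is a single edge. A step from a non-landmark $x$ continues until it first leaves $B(x)$ or the segment ends. A step from $x$ lies in a region with root $x$. Call it *complete* if it ends outside $B(x)$, in which case its weight is at least $\rho(x)$. Only the last step of a segment can be incomplete.

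Suppose the region of a step was damaged in batch $a>j$. Then the edges of the step were seeds of type $j$ in that batch. We give the step the label $a$, keeping segments labeled $j$, possibly single vertices, on both sides of it. The result is still a $j$-tour.

Now consider a segment $P$ labeled $j$. It consists of $m\ge0$ steps, where step $s$ goes from $x_{s-1}$ to $x_s$, has weight $w_s$, and lies in an undamaged region $R_s$. The neighboring segments have labels $a,a'>j$, with $(x_0,j)\in I_a$ and $(x_m,j)\in I_{a'}$.

*Case 1: $P$ has no complete step.* This is the only possible case when $j=k$. We relabel $P$ by $a''=\min\{a,a'\}$. The conditions at $x_0$ and $x_m$ hold by the closure property.

If $m=0$, nothing more is needed. Otherwise $m=1$ and $x_0,x_1\in B(x_0)$. If $a''\le k$, then Step 4 placed the alive edges of $R_{x_0}$ in $H_{a''}$. If $a''=k+1$, we replace $P$ by the query edge $(x_0,x_1)$.

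*Case 2: the first step is complete.* We replace $P$ by three segments:

1. the path $\pi(x_0)$, labeled $a$;
2. the concatenation of the substitutes $W(R_s,x_s)^*$ for $s=1,\dots,m$, labeled $j+1$;
3. the reverse of $\pi(x_m)$, labeled $a'$.

All three are alive, since the regions are undamaged. The substitutes lie in $H_{j+1}$. The paths $\pi(x_0)$ and $\pi(x_m)$ lie in $H_a$ and $H_{a'}$ by Step 4, or are represented by query edges. By closure, $(p(x_0),j+1)\in I_a$ and $(p(x_m),j+1)\in I_{a'}$.

It remains to bound the weight. If step $s$ is complete, then $\rho(x_{s-1})\le w_s$. If step $m$ is incomplete, then $\rho(x_{m-1})\le\rho(x_{m-2})+w_{m-1}\le2w_{m-1}$. Hence
$$\sum_s\rho(x_{s-1})\le3w(P),\qquad\rho(x_0)\le w(P),\qquad\rho(x_m)\le3w(P).$$
By (2) and (S1), the new weight is at most $(4+8\cdot29\cdot4)\,w(P)\le1000\,w(P)$. $\square$

## 5 Algorithm for Walk Sparsification: Proof of Theorem 3.2

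### 5.1 Robust Clusterings

Let $T$ be a set of *tokens* with a symmetric adjacency relation. Tokens *fail* online. A *chain with $s$ steps* is a sequence of $s+1$ tokens in which consecutive tokens are equal or adjacent.

A *clustering with diameter $s$ and overhead $\alpha$* is a family of disjoint non-empty subsets of $T$, called clusters, together with an algorithm that maintains a shrinking set of *live* tokens. We require the following:

- Initially, the live tokens are those covered by the clusters. A failed token is never live.
- Each failure removes at most $\alpha$ live tokens.
- Given two live tokens of one cluster, the algorithm returns a chain between them with at most $s$ steps that contains no failed token.

A *$\Delta$-system* is a set of tokens with two partitions, one into *switches* and one into *groups*. Each group has exactly $\Delta$ tokens, from $\Delta$ distinct switches. Two tokens are adjacent if they share a switch or a group.

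**Theorem 5.1.** *Let $T$ be a non-empty $q^8$-system with at most $\nu\le q^{3k}$ switches, where $|T|\ge q^{16}\nu$. In time $|T|q^{O(1)}$, a deterministic algorithm computes an integer $g\ge1$ and a clustering with:*

- *at most $\nu/q^g$ clusters, covering at least $|T|/\gamma^{2g-1}$ tokens;*
- *diameter $\lambda^{2g-1}$ and overhead $\gamma^{2g-1}$.*

*A failure is processed in time $q^{O(1)}$, and a chain is found in time $2^{O(k)}$.*

We prove this theorem in Section 6. Clusterings can be composed as follows.

**Observation 5.2.** *Take a clustering of $T$ with diameter $s\ge1$ and overhead $\alpha$. Form a system on some of its covered tokens, whose switches are given by the clusters and whose groups consist of pairwise adjacent tokens. Any clustering of this system with diameter $s'$ and overhead $\alpha'$ yields a clustering of $T$, with the same clusters, that has diameter $ss'$ and overhead $\alpha\alpha'$.*

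**Proof.** Report a token as failed to the second clustering when it stops being live in the first. Each step of a chain from the second clustering is then a step in $T$, or joins two live tokens of a cluster of the first. $\square$

### 5.2 Constructing the Sparsifier

We maintain a multiset of subwalks of the input walks, called *pieces*. Initially it is $\mathcal W$. To *keep* an edge or a piece is to add its edges to $S$. To *settle* a piece is to give it a substitute in $S$ and remove it from the multiset. The substitute of an input walk is the concatenation of the substitutes of its parts.

Let $M$ be the total number of edge occurrences in the pieces. While $M>\nu q^{21}$, we run a *phase*. After that, we keep every remaining piece as its own substitute.

We will show that each phase reduces $M$ by at least $M/(2q^2)$ and creates at most $4\nu$ new endpoints. By induction, there are then $O(q^2\log q)\le q^3/5$ phases, and never more than $\nu q^3$ endpoints.

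In a phase, $M$ denotes its value at the start of the phase, and $\tau=M/\nu\le q^{O(1)}$. The data structures of a phase store their own copies of its pieces.

**Step 1: Cutting.** An edge is *cut* if it occurs more than $\tau$ times, or if it was declared private in the previous phase (see Step 4). There are at most $\nu$ edges of each kind.

We keep each cut edge, and let it substitute for its own occurrences. We remove these occurrences, which splits the pieces. A piece whose two endpoints coincide is settled by a single-vertex walk. If fewer than $M/2$ edge occurrences remain, the phase ends.

**Step 2: Choosing a class.** At least $M/(2q)$ pieces remain. The *scale* of a piece is the power of two $\sigma$ such that its weight lies in $(\sigma/2,\sigma]$. Its *rank* is the maximum of $b$ and the ranks of its endpoints. There are $O(\log^2n)$ possible pairs of scale and rank. Let $\mathcal P_0$ be the largest class, with scale $\sigma$ and rank $l$. By (W1), every edge $e$ of these pieces has $r_b(e)\le l$.

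Orient the pieces of $\mathcal P_0$. If $l>b$, do this so that the first endpoint has rank $l$. By (W2) and the bound on the number of endpoints, there are at most $\nu'=\nu q^{3+b-l}$ distinct first endpoints.

For each vertex, divide the pieces of $\mathcal P_0$ that start there into as few *first slots* as possible, each of size at most $\lceil\tau\rceil$. Define *last slots* similarly. There are at most $2(\nu q^3+M/\tau)\le4\nu q^3$ slots.

**Step 3: Clustering.** We treat the pieces of $\mathcal P_0$ as tokens. Two pieces are adjacent if they share an endpoint, and a piece fails when one of its edges dies.

We maintain an integer $g$ and a clustering with at most $\nu'/q^g$ clusters. It covers at least $|\mathcal P_0|/\gamma^{2g}$ pieces, and has diameter $\lambda^{2g}$ and overhead $\gamma^{2g}$. Initially $g=0$, and the pieces are clustered by their first endpoint. We always have $g\le3k$. So by (1), a third of the covered pieces is at least $M/q^2$ pieces, and the overhead is at most $q$.

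In each first slot, greedily form groups of $q^8$ covered pieces from distinct clusters, until no more can be formed. Separately, do the same in each last slot.

Suppose one of these two groupings includes a third of the covered pieces. It defines a $q^8$-system with at least $M/q^2\ge q^{16}\nu'$ tokens. We apply Theorem 5.1 and Observation 5.2, add the returned integer to $g$, and repeat with the new clustering. All the stated bounds are preserved.

Otherwise, let $\mathcal P_1$ consist of the covered pieces that are in neither grouping. Then $|\mathcal P_1|\ge M/q^2$, and in each slot the pieces of $\mathcal P_1$ come from fewer than $q^8$ clusters.

A *node* is a pair of a slot and a cluster that share a piece of $\mathcal P_1$. It is located at the vertex of its slot. There are at most $4\nu q^{11}$ nodes. Each piece of $\mathcal P_1$ joins two nodes of the same cluster, so the pieces are the edges of a multigraph $Y$ on the nodes. Its degrees are at most $\lceil\tau\rceil$.

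**Step 4: Settling.** If $g=0$, all pieces at a last-slot node have the same two endpoints. We keep one of them for each such node and use it to settle the others. This settles all of $\mathcal P_1$.

Now assume $g\ge1$. A node is *light* if its degree in $Y$ is below $\tau/(16q^{13})$. A piece of $\mathcal P_1$ is *available* if it has no light end and contains no private edge. Initially no edge is private and no node is *claimed*.

While some node $x$ is joined by available pieces to $q^{34}$ distinct unclaimed nodes, we do the following.

1. Claim these $q^{34}$ nodes, and keep one available piece from $x$ to each of them.
2. Add a port of weight $\sigma$ from the vertex of $x$ to the supernode of its cluster. This supernode is created when first needed, and has rank $l+g$.
3. Choose $q^{19}$ of the pieces just kept. They are the *private pieces* of the port, and their edges become *private*. Their ends other than $x$ are the *leaves* of the port.

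Each node is claimed at most once, so we create at most $4\nu/q^{23}$ ports and at most $4\nu/q^3\le\nu$ private edges. By Step 1, at most $4\nu\tau/q^3\le M/(4q^2)$ pieces contain a private edge. At most $M/(4q^2)$ pieces have a light end. So at least $M/(2q^2)$ pieces are still available at the end, and we settle all of them.

- Suppose both ends of an available piece are claimed. Its substitute goes along a kept piece, a port, another port of the same supernode, and a kept piece. Its weight is at most $4\sigma$.
- Otherwise, the piece joins some node to an unclaimed node. Since the loop has stopped, there are at most $4\nu q^{11}\cdot q^{34}$ such pairs of nodes. We keep one available piece for each pair and use it as the substitute for all of them.

### 5.3 Analysis

**Size, (S1) and (S2).** A phase adds at most $5\nu q^{46}$ edges to $S$, so $|E(S)|\le\nu q^{50}$. It takes time $\nu q^{O(1)}$.

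Each piece receives a substitute of at most 8 times its weight. In one phase, a kept piece serves at most $2\lceil\tau\rceil$ pieces, and a port serves at most $q^{34}\lceil\tau\rceil$. An edge lies on at most $\tau$ kept pieces of the phase. Together with (W3), this gives (S1).

A phase creates at most $\nu'/q^g=\nu q^{3+b-(l+g)}$ supernodes, all of rank $l+g$. Summing over the phases gives (S2).

**Property (S3).** A *witness* of a port is a pair consisting of one of its leaves and a piece of $Y$ at that leaf. The witness is *lost* when its piece stops being live. Leaves are not light, so each port has at least $q^{19}\tau/(16q^{13})\ge\tau q^5$ witnesses. In one phase, a piece belongs to at most two witnesses.

We declare a port dead in two situations:

- one of its private edges dies;
- it loses at least $\tau q^5/(k+1)$ witnesses in a single batch.

There are at most $k$ batches, so an alive port always has a witness that is not lost. We keep a list of these witnesses.

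Consider a batch of $f$ deaths. An edge is private for at most one port. Within a phase this follows from the definition of availability, and across phases it follows from Step 1. So the first rule kills at most $f$ ports.

Among the pieces of one phase, at most $f\tau$ fail, and so at most $f\tau q$ stop being live. Hence the second rule kills at most $2(k+1)f/q^4\le f/q^3$ ports of that phase, and at most $f$ ports in total. The time spent is $fq^{O(1)}$.

**Property (S4).** For each of the two ports, take a witness that is not lost, and the private piece leading to its leaf. Both private pieces are alive.

The pieces of the two witnesses are live tokens of one cluster. They are joined by a chain of at most $\lambda^{2g}+1$ alive pieces. This gives a walk between the two ports that consists of at most $\lambda^{2g}+3\le2\beta^g$ pieces, including the two private ones.

Each piece contributes at most $\beta^l\sigma$ to the sum in (S4). The total is at most $2\beta^{l+g}\sigma$, as required. $\square$

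## 6 Robust Clustering: Proof of Theorem 5.1

### 6.1 The Pairing Step

A *link* is a pair of adjacent tokens, and it fails when the first of them fails. Suppose we have disjoint links, with an adjacency relation under which adjacent links contain adjacent tokens. A clustering of the links with diameter $s\ge1$ and overhead $\alpha$ then *lifts* to a clustering of the tokens, in which a token is live when its link is. The lifted clustering has diameter $2s+1\le3s$ and overhead $2\alpha$.

**Lemma 6.1.** *Consider a non-empty $\Delta$-system with $M$ tokens and at most $\nu$ switches. Let $\Delta,\Delta',z\le q^{O(1)}$ be powers of two, with $\Delta\ge64z$ and $M\ge16\Delta'\nu$. In time $Mq^{O(1)}$ we can compute one of the following.*

**(a)** *A clustering with diameter 7 and overhead 14. It has $O(\nu\Delta'z^2/\Delta^2)$ clusters, which cover at least $M/4$ tokens. A failure takes time $q^{O(1)}$, and a chain takes time $O(1)$.*

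**(b)** *At most $2z$ $\Delta'$-systems whose tokens are disjoint links, such that adjacent links contain adjacent tokens. Each system has at most $2\nu/z$ switches and at least $M/(64z)$ links, and together they have at least $M/32$ links. Each original group contributes at most $5\Delta/z$ tokens to the links of any one system. If $z=1$, there is a single system, with at most $\nu$ switches.*

**Proof.** *Classes.* Color the switches one at a time with $z$ colors. Each switch takes the color that creates the fewest same-colored pairs of tokens within groups. In total there are at most $\frac1z\cdot\frac M\Delta\binom\Delta2<\frac{M\Delta}{2z}$ such pairs.

Split the colors into at most $2z$ *classes*, each with at most $\lceil\nu/z\rceil\le2\nu/z$ switches. For $z=1$ there is one class. A *cell* is the set of tokens of one group whose switches lie in one class.

A token in a cell of size above $5\Delta/z$ belongs to at least $4\Delta/z$ same-colored pairs. So these cells contain at most $M/4$ tokens, and we discard them.

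*Links.* Let $h=\Delta/(8z)\ge8$ and $\mu=\lfloor M/(16\Delta'\nu)\rfloor\ge1$. We build a multigraph of *free* links on the switches, with at most $\mu$ links between any two switches. While some cell has $h$ unlinked tokens, we examine their $h$ distinct switches.

- If two of these switches are joined by fewer than $\mu$ free links, we form a new free link from the two corresponding tokens.
- Otherwise every two of them are joined by exactly $\mu$ free links. We remove these $\binom h2\mu$ links from the multigraph and call them a *clique*.

There are at most $2zM/\Delta$ cells, so at most $M/4$ tokens of the remaining cells stay unlinked. Thus we create at least $M/4$ links.

*Outcome (a).* Suppose at least $M/8$ links lie in cliques. We take the cliques as clusters of links, where two links are adjacent if they share a switch. There are $O(M/(h^2\mu))=O(\nu\Delta'z^2/\Delta^2)$ cliques.

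When a link fails, it stops being live. We also remove three more live links of its clique at each of its two switches, or all of them if fewer remain. The overhead is 7.

Call a pair of switches in a clique *broken* if all its $\mu$ links have failed. Suppose a switch $x$ still has a live link in the clique. Then fewer than $(h-1)\mu/3$ of its links there have failed, so it lies in fewer than $(h-1)/3$ broken pairs.

Since $h-2>2(h-1)/3$, any two such switches $x,x'$ have a third switch $y$ for which $(x,y)$ and $(y,x')$ are both unbroken. So any two live links of the clique are joined by a chain with 3 steps. We recompute a table of these switches $y$ after each failure, in time $O(h^3)$. Lifting gives (a).

*Outcome (b).* Otherwise at least $M/8$ links are free. For each switch $x$ in turn, while $x$ has unused free links to $\Delta'$ distinct switches, we form a group from $\Delta'$ such links. The new switch of each of these links is its end other than $x$. Two links that share a new group or a new switch contain tokens of a common old switch.

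At most $\nu\Delta'\mu\le M/16$ free links stay unused. Both ends of a link lie in the same class, so each class yields a $\Delta'$-system. We discard the systems with fewer than $M/(64z)$ links, which loses at most $M/32$ links. $\square$

### 6.2 The Recursion

We prove a slightly stronger statement by induction on $\lfloor\log_q\nu\rfloor$. Writing $M=|T|$, we assume only that
$$M/\nu\ge q^{15}\gamma^{\log_q\nu}, \tag{3}$$
and we produce at most $\nu/(4q^g)$ clusters. By (1), the hypothesis of Theorem 5.1 implies (3).

Every recursive call below is on a non-empty $q^8$-system whose switch bound is at most $\nu/q$. Such a system has at least $q^8$ switches, so the recursion terminates. There is always at least one cluster, so $g\le3k$.

**Step 1: Enlarging the groups.** Apply Lemma 6.1 with $(\Delta,z,\Delta')=(q^8,1,q^{14})$. Outcome (a) has $O(\nu/q^2)$ clusters, and we return it with $g=1$. Otherwise we obtain a $q^{14}$-system $T_1$, with at most $\nu$ switches and $|T_1|\ge M/32$.

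**Step 2: Branching.** Apply Lemma 6.1 to $T_1$ with $(\Delta,z,\Delta')=(q^{14},q^9,q^8)$. Outcome (a) again has $O(\nu/q^2)$ clusters. Lifted to $T$, it has diameter 21 and overhead 28, and covers at least $M/128$ tokens. We return it with $g=1$.

Otherwise we obtain at most $2q^9$ $q^8$-systems, which we call *branches*. Each has at most $\nu'=2\nu/q^9$ switches and at least $2^{-12}(M/\nu)\nu'$ links. Since $\nu'\le\nu/q$ and $\gamma\ge2^{12}$, each branch satisfies (3).

**Step 3: Clustering the branches.** Recurse on every branch. Choose $g_1$ so that the branches returning $g_1$ contain at least a $1/(3k)$ fraction of all the links. Lift the clusterings of these branches to $T_1$. Together they form a clustering with:

- at most $2q^9\cdot\nu'/(4q^{g_1})=\nu/q^{g_1}$ clusters;
- diameter $3\lambda^{2g_1-1}$ and overhead $2\gamma^{2g_1-1}$;
- at least $|T_1|/(96k\gamma^{2g_1-1})$ covered tokens.

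By (1), the last quantity is at least $10|T_1|/q$.

**Step 4: Merging the branches.** Inside each group of $T_1$, greedily form new groups of $q^8$ covered tokens from distinct branches. Such tokens lie in distinct clusters.

A group of $T_1$ contributes at most $5q^5$ tokens to each branch. So at most $5q^{13}$ of its $q^{14}$ tokens are covered but left over. In total this is at most $5|T_1|/q$ tokens, which is at most half of the covered ones.

We thus obtain a $q^8$-system $T_2$ whose switches are given by the clusters of Step 3. It has at most $\nu/q^{g_1}$ switches, and
$$|T_2|\ge\frac{M}{32\cdot192\,k\,\gamma^{2g_1-1}}\ge\frac{M}{\gamma^{2g_1}}.$$
Since $q\ge\gamma^2$, it satisfies (3). We recurse on $T_2$, and let $g_2$ be the returned integer. We then compose the two clusterings by Observation 5.2, lift the result to $T$, and return it with $g=g_1+g_2$.

**Analysis.** There are at most $\nu/(4q^g)$ clusters. They cover at least $M/\gamma^{2g_1+2g_2-1}=M/\gamma^{2g-1}$ tokens. The diameter and the overhead are at most
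$$3\cdot3\lambda^{2g_1-1}\cdot\lambda^{2g_2-1}\le\lambda^{2g-1}\qquad\text{and}\qquad2\cdot2\gamma^{2g_1-1}\cdot\gamma^{2g_2-1}\le\gamma^{2g-1}.$$

The calls in Steps 3 and 4 have at most $2M$ tokens in total, and the recursion depth is at most $3k$. So the running time is $2^{3k}Mq^{O(1)}=Mq^{O(1)}$. By the same induction as for the overhead and the diameter, a failure causes $\gamma^{O(g)}\le q$ clique updates, and a chain is assembled in time $2^{O(g)}$. $\square$

## Appendix A: Proof of Theorem 1.1

**Worst-case update time.** First assume integer lengths in $[1,n^2]$. The passage from batches to worst-case bounds follows [NSW17, JS21]. We include a short proof.

We run the algorithm of Theorem 4.1 in a virtual memory with $q^{O(k)}$ addresses, all initially zero. Its dictionaries can then be directly addressed tables. We store this memory as a $q$-ary trie of depth $O(k)$, made persistent by path copying [DSST89]. A read takes time $O(k)$, a write takes time $O(kq)$, and earlier states remain available.

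For each $0\le i\le k$ and each time $t$ divisible by $q^{k-i}$, we compute a *level-$i$ state* that represents $G$ after $t$ updates.

- For $i=0$, we initialize from scratch. The edge list comes from the previous level-0 state and the logged updates.
- For $i>0$, we take the latest level-$(i-1)$ state that is complete at time $t$. We apply all later updates, up to time $t$, as batch $i$.

For $i<k$, this work is spread evenly over the next $q^{k-i}$ updates. For $i=k$, it is done at once. All states for time 0 are empty.

The level-$(i-1)$ state that we use represents a time later than $t-2q^{k-i+1}$, so the batch has the permitted size. Each level costs time $q^{O(1)}$ per update, for a total of $O(n^\epsilon)$.

Queries only read the current level-$k$ state, with overhead $O(k)$. A level-$i$ state and all states derived from it become obsolete after $O(q^{k-i})$ updates, so their memory can be reused.

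**General lengths.** For $0\le i\le\lceil\log_n\Lambda\rceil+1$, let $G_i$ contain the edges of length $\ell(e)\le n^{i+1}$, with the new lengths $\lceil\ell(e)/n^{i-1}\rceil\in[1,n^2]$.

The quantity $n^{i-1}\mathrm{dist}_{G_i}(u,v)$ is always at least $\mathrm{dist}_G(u,v)$. It is at most $2\,\mathrm{dist}_G(u,v)$ when $n^i\le\mathrm{dist}_G(u,v)\le n^{i+1}$.

We run the algorithm on each of these $O(L)$ graphs and return the smallest rescaled estimate. If a path is requested, we report it from the graph that attains this minimum. $\square$

## Appendix B: Proof of Lemma 4.2

Write $B(y,s)=\{v:d(y,v)<s\}$, and let $t=\lfloor\frac14\log_{10}q\rfloor$. Then $Q^{1/t}=O(1)$.

**Scales.** Let $y$ be a non-landmark with $\rho(y)<\infty$. Consider the $t+1$ largest powers of 10 that are at most $\rho(y)$. The balls around $y$ with these radii have between 1 and $Q$ vertices. So there is a power of 10, denoted $\sigma(y)$, with
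$$\rho(y)/10^{t+1}\le\sigma(y)\le\rho(y)/10\qquad\text{and}\qquad|B(y,10\sigma(y))|\le Q^{1/t}\,|B(y,\sigma(y))|.$$
Only $O(\log n)$ different scales occur.

**Trees.** For each scale $\sigma$, choose a maximal set of *centers* among the vertices of that scale, such that their balls of radius $\sigma$ are disjoint. For each center $v$, take a shortest-path tree of $B(v,3\sigma)$ rooted at $v$. It lies in $B(v)$, so it avoids landmarks.

Every vertex $y$ of scale $\sigma$ has a center $v$ with $d(y,v)<2\sigma$. For this center, $B(y,\sigma)\subseteq B(v,3\sigma)\subseteq B(y)$.

Suppose several trees of scale $\sigma$ share a vertex. Among their centers, let $v$ minimize $|B(v,\sigma)|$. The disjoint radius-$\sigma$ balls of all these centers lie in $B(v,7\sigma)$. So there are at most $Q^{1/t}=O(1)$ such trees.

Decompose each tree into heavy paths, and add a shortcut for every dyadic interval of every heavy path. Any tree path can then be traversed with $O(\log^2n)$ edges and the same weight. An edge lies on $O(\log n)$ shortcuts per tree, and hence on $O(\log^2n)$ shortcuts in total.

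**Walks.** Let $y\in B(x)$, and follow a shortest path from $x$ to $y$. All its vertices lie in $B(x)$.

At the current vertex $y'$, let $y''$ be the last vertex of the path with $d(y',y'')<\sigma(y')$. Travel from $y'$ to $y''$ in the tree of the center of $y'$. This has weight less than $6\sigma(y')$ and stays inside $B(y')$. If $y''=y$, stop. Otherwise take the next edge of the path, and repeat.

Every round except the last advances by at least $\sigma(y')$, and so its weight is at most 7 times its advance. The last round has weight at most $\rho(y')\le2\rho(x)$. The total weight is at most $9\rho(x)$.

Finally, $\rho(y')\ge\rho(x)-d(x,y')>d(y',y)$. So every round except the last removes at least a $10^{-t-1}$ fraction of the remaining distance. There are therefore $O(q^{1/4}\log n)$ rounds, and the walk has $O(q^{1/4}\log^3n)\le q/4$ edges.

All these computations take place inside balls of at most $Q$ vertices, each of degree at most $Q$. The running time is $N_jq^{O(1)}$. $\square$
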